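\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}

\begin{document}
\title{Unit Equations with Almost Exponentially Many Solutions}
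\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every large $r$ there is a subgroup of $\RR^\times$ of rank at most $r$ in which the equation $u+v=1$ has at least $\exp\big(r/(\log r)^{4+o(1)}\big)$ solutions. Thus the exponential upper bounds of Evertse and of Beukers--Schlickewei are sharp up to a power of $\log r$ in the exponent.

The solutions come from square roots of smooth elements modulo squares of smooth ideals in a multiquadratic field of large degree. They lie in a quadratic extension of this field, which is selected by the pigeonhole principle.
\end{abstract}

\tableofcontents

\section{Introduction}
Our aim is to determine, up to logarithmic factors in the exponent, how many solutions the unit equation
\begin{equation*}
    u+v=1,\qquad u,v\in\Gamma,
\end{equation*}
can have in terms of the rank of a finitely generated group $\Gamma\subset\CC^\times$. Write $M(r)$ for the largest number of solutions among all such groups of rank at most $r$. Evertse \cite{Eve} proved that there are at most $3\cdot 7^{[L:\QQ]+2|S|}$ solutions when $\Gamma$ is the group of $S$-units of a number field $L$. Beukers--Schlickewei \cite{BS} proved that a finitely generated subgroup of $(\CC^\times)^2$ of rank $\rho$ contains at most $2^{8\rho+8}$ solutions $(u,v)$, so that
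\begin{equation*}
    M(r)\le 2^{16r+8}.
\end{equation*}

The classical examples are far from these bounds. For suitable sets of $s$ rational primes, Erd\H{o}s--Stewart--Tijdeman \cite{EST} found $\exp\big((4-\epsilon)\sqrt{s/\log s}\big)$ solutions, and they conjectured that the maximum over $\QQ$ is $\exp(s^{2/3+o(1)})$. Konyagin--Soundararajan \cite{KS} found $\exp(s^{2-\sqrt2-\epsilon})$ solutions. This is the best published lower bound for $M(r)$ that we know of. It leaves the exponent of $r$ in $\log M(r)$ anywhere between $2-\sqrt2$ and $1$. We prove that the exponent is $1$.

\subsection{Square roots and quadratic extensions}
We first describe the mechanism informally, over $\QQ$. Call an integer smooth if its prime factors lie in a given set. Let $m$ and $b$ be smooth, of sizes about $H^4$ and $H$, and suppose that $m$ is a square modulo $b^2$. Then
\begin{equation*}
    x^2-m=Db^2
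\end{equation*}
with $x$ and $D$ of size about $H^2$. Both of the numbers $x\pm b\sqrt D$ divide $m$, so
\begin{equation*}
    \frac{b\sqrt D+x}{2b\sqrt D}+\frac{b\sqrt D-x}{2b\sqrt D}=1
\end{equation*}
is a solution in $\QQ(\sqrt D)$ which involves only the given primes and those dividing $2D$. If there are about $X^\alpha$ smooth integers up to $X$, we have about $H^{5\alpha}$ pairs $(m,b)$ and $H^2$ values of $D$. Some value of $D$ therefore occurs many times as soon as $\alpha>2/5$.

The same argument works over a totally real field of large degree. The class group, the units and the shape of the ideal lattices together cost only a fixed power of the discriminant. The outcome is the following statement, whose constants are absolute.

\begin{theorem}\label{criterion}
Let $K$ be a totally real field of degree $n$ and root discriminant $\delta=|d_K|^{1/n}$. Let $q\ge16$ be a real number, let $k\ge\log(\delta q)$ be an integer, and put
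\begin{equation*}
    t=\lceil 100\,k\,q^{2/5}\rceil.
\end{equation*}
Assume that $K$ has at least $3tn$ prime ideals whose norms are odd and lie in $[q/4,q]$. Then there are an extension $L/K$ of degree at most $2$ with a real place, and a set $S$ of at most $7tn$ places of $L$ including the archimedean ones, such that $u+v=1$ has at least $e^{kn}$ solutions in $S$-units of $L$.
\end{theorem}

\subsection{Main theorem on the unit equation}
In Theorem \ref{criterion}, the bound for $|S|$ exceeds the exponent $kn$ by a factor of order $q^{2/5}$. We therefore want fields of very large degree in which $q$ can be taken small. Multiquadratic fields are suitable, because all their residue degrees are at most $2$, while $\log\delta$ is only about $\log n\log\log n$. They give our main result.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. For every sufficiently large $r$, there are a number field $L\subset\RR$ and a set $S$ of at most $r$ places of $L$, including the archimedean ones, such that $u+v=1$ has at least
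\begin{equation*}
    \exp\Big(\frac{c\,r}{(\log r)^4(\log\log r)^8}\Big)
\end{equation*}
solutions in $S$-units of $L$. Consequently
\begin{equation*}
    \lim_{r\to\infty}\frac{\log\log M(r)}{\log r}=1.
\end{equation*}
\end{theorem}

In particular, neither of the upper bounds above can be replaced by $\exp(O(r^{\theta}))$ with $\theta<1$, or even by $\exp(O(r/(\log r)^{A}))$ with $A>4$. Two limitations should be stated. We do not prove that $M(r)\ge e^{cr}$; see Remark \ref{exponential remark}. Moreover, the degree of $L$ grows with $r$, so the theorem says nothing about the conjecture of \cite{EST} over $\QQ$.

Let us compare the proof with earlier work. Fixing a popular cofactor by the pigeonhole principle is the method of \cite{EST}, and making the cofactor smaller by a congruence to a varying smooth modulus is the method of \cite{KS}. In \cite{KS} the congruence is produced by a second pigeonhole argument, which restricts the size of the modulus and leads to the condition $\alpha>\sqrt2-1$. Here it is solved by extracting a square root. The price is a change of field, and the condition becomes $\alpha>2/5$. The use of the equation $x^2-m=Db^2$ to produce quadratic fields of small discriminant is familiar from work on the divisibility of class numbers, for example \cite{Sou}.

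The idea of letting the degree grow while the norms of the primes stay small comes from OpenAI's disproof of the unit distance conjecture; see \cite{ABG}. Bloom--Sawin--Schildkraut--Zhelezov \cite{BSSZ} used fields of large degree for the sum-product problem, and also to obtain many solutions of unit equations with a large number of unknowns.

\subsection{Organization of the paper}
In \S\ref{ideals} we collect three estimates on ideals which are uniform in the degree. In \S\ref{solutions} we construct and count the solutions, which proves Theorem \ref{criterion}. In \S\ref{fields} we verify its hypothesis for multiquadratic fields and deduce Theorem \ref{main}.

\section{Ideals and small generators}\label{ideals}
This section provides the estimates that allow us to treat ideals like rational integers. They are all standard, but we need their dependence on the degree to be explicit.

\subsection{Notation and a count of ideals}
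Let $K$ be a totally real field of degree $n$, with ring of integers $\CO_K$ and root discriminant $\delta\ge1$. Ideals are nonzero and integral unless they are called fractional, and $\Nm$ is the absolute norm. We embed $K$ in $\RR^n$ by its real embeddings $\sigma$. For $\xi\in\RR^n$ we put
\begin{equation*}
    |\xi|_\infty=\max_\sigma|\xi_\sigma|,\qquad |\xi|_2=\Big(\frac1n\sum_\sigma\xi_\sigma^2\Big)^{1/2}.
\end{equation*}
An ideal $\fa$ is a lattice of covolume $\delta^{n/2}\Nm\fa$, and it has at most $\log_2\Nm\fa$ prime factors. By Dirichlet's unit theorem, $\CO_K^\times/(\CO_K^\times)^2$ has order $2^n$.

\begin{lemma}\label{count}
For $Z\ge1$, the number of ideals of norm at most $Z$ is bounded by each of
\begin{equation*}
    2^nZ^2\qquad\text{and}\qquad Z\,e^n\Big(1+\frac{\log Z}{n}\Big)^n.
\end{equation*}
\end{lemma}
\begin{proof}
We may assume $Z>1$. For real $s>1$, comparison of the Euler products bounds the number of these ideals by
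\begin{equation*}
    Z^s\zeta_K(s)\le Z^s\zeta(s)^n\le Z^s\Big(1+\frac1{s-1}\Big)^n.
\end{equation*}
Take $s=2$ for the first bound and $s=1+n/\log Z$ for the second.
\end{proof}

\subsection{Geometry of ideal lattices}
\subsubsection*{Small representatives of residue classes}
We use the following transference theorem, in which lengths are the usual Euclidean ones.

\begin{theorem}\cite[Theorem 2.2]{Ban}\label{transference}
Let $\Lambda\subset\RR^n$ be a lattice with covering radius $\mu(\Lambda)$, and let $\lambda_1(\Lambda^*)$ be the length of a shortest nonzero vector of its dual. Then $\mu(\Lambda)\lambda_1(\Lambda^*)\le n/2$.
\end{theorem}

\begin{lemma}\label{covering}
For every ideal $\fa$ and every $\xi\in\RR^n$, there is $\lambda\in\fa$ with
\begin{equation*}
    |\xi-\lambda|_2\le\tfrac12\,\delta\,(\Nm\fa)^{1/n}.
\end{equation*}
\end{lemma}
\begin{proof}
The dual lattice of $\fa$ is the inverse of the product of $\fa$ and the different. It is a fractional ideal of norm $(\delta^n\Nm\fa)^{-1}$. By the inequality of arithmetic and geometric means, its nonzero vectors have Euclidean length at least $\sqrt n\,\delta^{-1}(\Nm\fa)^{-1/n}$. Theorem \ref{transference} gives $\mu(\fa)\le\frac12\sqrt n\,\delta(\Nm\fa)^{1/n}$, and it remains to divide by $\sqrt n$.
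\end{proof}

\subsubsection*{Small generators with a common cofactor}
\begin{lemma}\label{cofactor}
Let $\CP$ be a set of $T$ prime ideals of norm at most $q$, and let $1\le j\le T$. There are an ideal $\fc$ with $\Nm\fc\le\delta^{n/2}$ and a set $\CA$ of at least
\begin{equation*}
    (T/j)^j(2\delta)^{-n}
\end{equation*}
ideals, each a product of $j$ distinct members of $\CP$, such that for every $\fa\in\CA$ the ideal $\fa\fc$ has a generator $a$ with $|a|_\infty\le\delta^{1/2}q^{j/n}$.
\end{lemma}
\begin{proof}
There are $\binom Tj\ge(T/j)^j$ products $\fa$ of $j$ distinct members of $\CP$. By Minkowski's theorem for a cube, each of them contains an element $a\ne0$ with
\begin{equation*}
    |a|_\infty\le\delta^{1/2}(\Nm\fa)^{1/n}\le\delta^{1/2}q^{j/n}.
\end{equation*}
Then $(a)=\fa\fc$ for an ideal $\fc$ of norm at most $\delta^{n/2}$. By the first bound of Lemma \ref{count}, there are at most $(2\delta)^n$ possibilities for $\fc$. We keep one that occurs most often.
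\end{proof}

\section{Solutions in a quadratic extension}\label{solutions}
Here we prove Theorem \ref{criterion}, whose notation and hypotheses are in force throughout the section. We attach an extension of degree at most $2$ to each member of a large family of triples of ideals. We then show that one extension is shared by many triples, and that these triples give many distinct solutions.

Note that $k\ge3$, since $q\ge16$. Put
\begin{equation*}
    h=kn,\qquad T=tn,\qquad Z=(8\delta^2)^n(4q)^{2h}.
\end{equation*}
We have $T\ge2h$ and $T\ge n\log\delta$.

\subsection{Admissible triples}\label{triples}
\subsubsection*{Choice of two families}
Let $\CP$ be a set of $3T$ prime ideals with odd norms in $[q/4,q]$, and choose a subset $\CP_1\subset\CP$ of size $T$. Lemma \ref{cofactor}, applied to $\CP_1$ with $j=2h$, gives an ideal $\fc$ and a family $\CA$. For each $\fa\in\CA$ we fix a generator $a$ of $\fa\fc$ as in that lemma. Thus
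\begin{equation}\label{family A}
    |\CA|\ge\Big(\frac{T}{2h}\Big)^{2h}(2\delta)^{-n},\qquad |a|_\infty\le\delta^{1/2}q^{2k}.
\end{equation}

The ideal $\fc$ has at most $\frac n2\log_2\delta\le T$ prime factors. Hence we can choose a set $\CP_2\subset\CP\setminus\CP_1$ of $T$ primes not dividing $\fc$. Lemma \ref{cofactor}, applied to $\CP_2$ with $j=h$, gives an ideal $\fc'$ and a family $\CB$ with
\begin{equation}\label{family B}
    |\CB|\ge\Big(\frac Th\Big)^h(2\delta)^{-n}.
\end{equation}
For each $\fb\in\CB$ we fix a generator $b$ of $\fb\fc'$. By construction, all the elements $a$ are prime to all the ideals $\fb$, and
\begin{equation}\label{norm b}
    (q/4)^h\le\Nm\fb\le q^h.
\end{equation}

\begin{definition}
A triple $(\fa,\fa',\fb)\in\CA\times\CA\times\CB$ is called admissible if $aa'$ is a square modulo $\fb^2$, where $a$ and $a'$ are the fixed generators of $\fa\fc$ and $\fa'\fc$.
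\end{definition}

\begin{lemma}\label{many triples}
There are at least $(T/2h)^{5h}(2\delta)^{-3n}$ admissible triples.
\end{lemma}
\begin{proof}
Fix $\fb\in\CB$. Sort the ideals $\fa\in\CA$ into at most $2^h$ classes according to the quadratic residue symbols of $a$ at the $h$ primes dividing $\fb$. By the Cauchy--Schwarz inequality, at least $2^{-h}|\CA|^2$ ordered pairs $(\fa,\fa')$ have both members in the same class.

For such a pair, $aa'$ is a nonzero square modulo each prime dividing $\fb$. These primes have odd norm, so $aa'$ is a square modulo $\fb^2$ by Hensel's lemma and the Chinese remainder theorem. The number of admissible triples is therefore at least $2^{-h}|\CA|^2|\CB|$, and we conclude by \eqref{family A} and \eqref{family B}.
\end{proof}

\subsubsection*{Choice of the square root}
\begin{lemma}\label{root}
For every admissible triple there is $x\in\CO_K$ such that $\Delta=x^2-aa'$ has the following properties.
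\begin{enumerate}[(1)]
    \item $\sigma(\Delta)>0$ for at least one real embedding $\sigma$. In particular $\Delta\ne0$.
    \item $(\Delta)=\fb^2\fd$ for an ideal $\fd$ with $\Nm\fd\le Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $R=\delta q^{2k}$. Then $|aa'|_\infty\le R^2$ by \eqref{family A}, and $\delta(\Nm\fb^2)^{1/n}\le R$ by \eqref{norm b}. Take any square root of $aa'$ modulo $\fb^2$. By Lemma \ref{covering}, its residue class contains an element $x$ with
\begin{equation*}
    |x-(2R,\dots,2R)|_2\le R/2.
\end{equation*}
It follows that $\frac32R\le|x|_2\le\frac52R$.

By the lower bound, some embedding satisfies $\sigma(x)^2\ge\frac94R^2>\sigma(aa')$. This proves (1).

By the upper bound and the inequality of the means,
\begin{equation*}
    |\Nm\Delta|^{1/n}\le\frac1n\sum_\sigma|\sigma(\Delta)|\le|x|_2^2+R^2\le8R^2.
\end{equation*}
Since $\Delta\in\fb^2$, we can write $(\Delta)=\fb^2\fd$ with $\fd$ integral. Using \eqref{norm b} once more, we get
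\begin{equation*}
    \Nm\fd\le(8\delta^2)^nq^{4h}(q/4)^{-2h}=Z.\qedhere
\end{equation*}
\end{proof}

We fix such an $x$ for every admissible triple. The triple then determines $\Delta$, the ideal $\fd$ and the field $K(\sqrt\Delta)$, which we take inside a fixed algebraic closure of $K$.

\subsection{A common extension}
\begin{proposition}\label{common}
There are an ideal $\fd$, a field $L$, and a set $\CT$ of at least $2^{4h}e^{h}$ admissible triples, such that every triple in $\CT$ has $(\Delta)=\fb^2\fd$ and $K(\sqrt\Delta)=L$.
\end{proposition}
\begin{proof}
The element $\Delta/b^2$ generates the fractional ideal $\fd\,\fc'^{-2}$. Once $\fd$ is given, $\Delta/b^2$ is thus determined up to a unit, and there are at most $2^n$ possibilities for $K(\sqrt\Delta)$. By the second bound of Lemma \ref{count}, the number of pairs $(\fd,K(\sqrt\Delta))$ that occur is at most
\begin{equation*}
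    Z\,(2e)^n\Big(1+\frac{\log Z}{n}\Big)^n.
\end{equation*}
By Lemma \ref{many triples} and the definition of $Z$, one of these pairs is shared by a set $\CT$ of triples with
\begin{equation}\label{raw count}
    2^{-4h}|\CT|\ge\Big(\frac{t^5}{2^{13}k^5q^2}\Big)^{kn}
    \Big(128\,e\,\delta^5\Big(1+\frac{\log Z}{n}\Big)\Big)^{-n}.
\end{equation}

It remains to estimate the two factors. Since $t\ge100kq^{2/5}$, we have
\begin{equation*}
    \frac{t^5}{2^{13}k^5q^2}\ge\frac{10^{10}}{2^{13}}>e^{14}.
\end{equation*}
Next, the inequalities $k\ge3$, $\log\delta\le k$ and $\log q\le k$ give
\begin{equation}\label{log Z}
    \frac{\log Z}{n}=\log8+2\log\delta+2k\log(4q)\le3k+2k\log(4q)\le4k^2.
\end{equation}
As $\delta^5\le e^{5k}$ and $128e(1+4k^2)\le e^{8k}$, the right side of \eqref{raw count} is at least $e^{14kn}e^{-13kn}=e^h$.
\end{proof}

\begin{remark}
The ideals $\fd$ have to be counted with the second bound of Lemma \ref{count}, which is linear in $Z$ up to a logarithmic factor for each archimedean place. The exponent $2/5$ depends on this. For the cofactors $\fc$ and $\fc'$ the first bound is enough, because their norms involve only the discriminant.
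\end{remark}

\subsection{Construction of the solutions}
Let $\fd$, $L$ and $\CT$ be as in Proposition \ref{common}. Then $[L:K]\le2$, and $L$ has a real place by Lemma \ref{root}(1). The case $L=K$ is allowed.

\subsubsection*{The set of places}
Let $S_K$ consist of the archimedean places of $K$, the primes in $\CP_1\cup\CP_2$, and the primes dividing $2\fc\fd$. Let $S$ be the set of places of $L$ above $S_K$.

\begin{lemma}\label{size of S}
We have $|S|\le7tn$.
\end{lemma}
\begin{proof}
The set $S_K$ contains $n$ archimedean places, $2T$ primes from $\CP_1\cup\CP_2$, at most $n$ primes dividing $2$, at most $T$ primes dividing $\fc$, and at most $\log_2Z$ primes dividing $\fd$. Since $\log(4q)\le2q^{2/5}$, the middle expression in \eqref{log Z} is at most $7kq^{2/5}$. Therefore
\begin{equation*}
    2n+\log_2Z\le13kq^{2/5}n\le T/2.
\end{equation*}
Thus $|S_K|\le\frac72T$, and $|S|\le2|S_K|\le7T$.
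\end{proof}

\subsubsection*{Counting distinct solutions}
For a triple in $\CT$, choose $z\in L$ with $z^2=\Delta$ and put
\begin{equation}\label{solution}
    u=\frac{z+x}{2z},\qquad v=\frac{z-x}{2z}.
\end{equation}
Clearly $u+v=1$.

\begin{lemma}\label{distinct}
The numbers $u$ and $v$ in \eqref{solution} are $S$-units. A given pair $(u,v)$ arises from at most $2^{4h}$ triples in $\CT$.
\end{lemma}
\begin{proof}
The algebraic integer $z$ is an $S$-unit, because $z^2$ generates $\fb^2\fd$. The algebraic integers $z+x$ and $z-x$ have product $-aa'$, which generates $\fa\fa'\fc^2$. Hence they are $S$-units too. Since $2$ is an $S$-unit, the first assertion follows.

The element $4uv=-aa'/\Delta$ belongs to $K$, and it generates the fractional ideal
\begin{equation*}
    \fa\fa'\,\fb^{-2}\cdot\fc^2\fd^{-1}.
\end{equation*}
The ideals $\fc$ and $\fd$ are the same for all triples in $\CT$, so $(u,v)$ determines $\fa\fa'\fb^{-2}$. As $\CP_1$ and $\CP_2$ are disjoint, it determines both $\fb$ and $\fa\fa'$. The ideal $\fa\fa'$ has at most $4h$ distinct prime factors and $\fa$ is a squarefree divisor of it. This leaves at most $2^{4h}$ choices for $\fa$, and each choice determines $\fa'$.
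\end{proof}

By Proposition \ref{common} and Lemma \ref{distinct}, there are at least $e^h=e^{kn}$ solutions in $S$-units of $L$. Together with Lemma \ref{size of S}, this proves Theorem \ref{criterion}.

\section{Explicit base fields}\label{fields}
We now apply Theorem \ref{criterion} to multiquadratic fields. Let $p_1=2<p_2<\cdots$ be the rational primes, and put
\begin{equation*}
    K_d=\QQ(\sqrt{p_1},\dots,\sqrt{p_d}).
\end{equation*}
This field is totally real of degree $n=2^d$, with Galois group $(\ZZ/2\ZZ)^d$.

\subsection{Discriminant and small primes}
\begin{lemma}\label{multiquadratic}
The following statements hold for all sufficiently large $d$.
\begin{enumerate}[(1)]
    \item The root discriminant $\delta$ of $K_d$ satisfies $\log\delta\le\frac32d\log d$.
    \item For every real $P\ge2p_d$, the field $K_d$ has at least $nP/(9\log P)$ prime ideals whose norms are odd and lie in $[P^2/4,P^2]$.
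\end{enumerate}
\end{lemma}
\begin{proof}
By the conductor-discriminant formula, the discriminant of $K_d$ is the product of the discriminants of its $n-1$ quadratic subfields. Each of these divides $4p_1\cdots p_d$. Hence $\delta\le4p_1\cdots p_d$, and (1) follows from the prime number theorem.

For (2), let $p\in(P/2,P]$ be a prime with $p\equiv\pm3\pmod 8$. Since $p>p_d$, it is unramified in $K_d$. Its decomposition group is therefore a cyclic subgroup of $(\ZZ/2\ZZ)^d$. This subgroup is nontrivial because $p$ is inert in $\QQ(\sqrt2)$, so it has order $2$. Thus exactly $n/2$ prime ideals lie above $p$, each of norm $p^2$. By the prime number theorem modulo $8$, the number of these primes $p$ is asymptotic to $P/(4\log P)$. This proves (2).
\end{proof}

\subsection{Choice of the parameters}
For large $d$, put
\begin{equation*}
    k=\lceil2d\log d\rceil,\qquad P=(20000\,k\log k)^5,\qquad q=P^2,\qquad t=\lceil100kP^{4/5}\rceil.
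\end{equation*}
Then $P\ge2p_d$ and $\log P\le6\log k$. By Lemma \ref{multiquadratic}(1),
\begin{equation*}
    \log(\delta q)\le\tfrac32d\log d+12\log k\le k.
\end{equation*}
Moreover,
\begin{equation*}
    27\,t\log P\le27\cdot101kP^{4/5}\cdot6\log k\le(20000\,k\log k)\,P^{4/5}=P.
\end{equation*}
By Lemma \ref{multiquadratic}(2), the field $K_d$ therefore has at least $3tn$ prime ideals with odd norms in $[q/4,q]$.

All the hypotheses of Theorem \ref{criterion} are now verified. We obtain a field $L$, which we embed in $\RR$ by one of its real places, and a set $S$ for which the unit equation has at least $e^{kn}$ solutions. With the absolute constant $C=707\cdot20000^4$, we have
\begin{equation*}
    |S|\le7tn\le r_d,\qquad\text{where}\quad r_d=C\,2^d\,k^5(\log k)^4.
\end{equation*}

Given a large $r$, let $d$ be the largest integer with $r_d\le r$. Since $r_{d+1}/r_d\to2$, we have $r_d\ge r/3$. Since $d\le\log_2r$, we also have $k\ll\log r\log\log r$ and $\log k\ll\log\log r$. It follows that
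\begin{equation*}
    kn=\frac{r_d}{Ck^4(\log k)^4}\gg\frac{r}{(\log r)^4(\log\log r)^8}.
\end{equation*}
This is the first assertion of Theorem \ref{main}. The group of $S$-units has rank $|S|-1<r$, so together with \cite{BS} we get
\begin{equation*}
    \frac{c\,r}{(\log r)^4(\log\log r)^8}\le\log M(r)\le(16r+8)\log2.
\end{equation*}
The second assertion follows, and Theorem \ref{main} is proved.

\begin{remark}\label{exponential remark}
The logarithmic loss comes only from the growth of the root discriminant of $K_d$. Suppose that the hypothesis of Theorem \ref{criterion} held, with fixed $q$ and $k$, for totally real fields of arbitrarily large degree. Then the theorem would give $M(r)\ge e^{kr/(7t)}$ for infinitely many $r$. We do not know whether such fields exist, and we leave open whether $M(r)$ grows exponentially.
\end{remark}

\end{document}
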